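\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\ff}{\mathfrak f}
\newcommand{\U}{\mathrm U}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Ut}{\widetilde{\mathrm U}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\latt}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}

\begin{document}

\title{Stable reflectivity of Lorentzian Eisenstein lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

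\begin{abstract}
We prove that every Hermitian lattice of signature $(n,1)$ over the Eisenstein integers becomes reflective when sufficiently many orthonormal vectors are added to it. In particular, every integral Lorentzian Eisenstein lattice whose rank is large in terms of its determinant is reflective. For the form $-N\abs{x_0}^2+\abs{x_1}^2+\dots+\abs{x_n}^2$ with $N\ge2$ we show that the discriminant kernel is generated by reflections as soon as $n\geq\max(N,3)$. It follows that complex hyperbolic reflection groups of finite covolume exist in every dimension, and that the number of their commensurability classes tends to infinity through the odd dimensions.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

In this paper we ask which arithmetic groups acting on the complex ball are generated by reflections. In real hyperbolic space such groups are exceptional. Reflection groups of finite covolume exist only in bounded dimension by theorems of Vinberg \cite{Vin84} and Prokhorov \cite{Pro86}, and only finitely many are arithmetic and maximal \cite{ABSW08,Nik07}. In higher rank the opposite holds. Kneser \cite{Kne81} proved that for an even lattice of real Witt index at least two which contains a root and satisfies mild conditions at $2$ and $3$, the reflections generate a subgroup of finite index in the orthogonal group.

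The complex ball has rank one, and it has been expected to resemble real hyperbolic space. Kapovich \cite[Conjecture 10.10 (1)]{Kap19} conjectured that no lattice in $\PU(n,1)$ is generated by reflections when $n$ is large; the question is also raised in \cite{Bel16,MPP21}. Examples come from hypergeometric monodromy \cite{DM86}, from Allcock's work on Lorentzian lattices \cite{All00,All00a}, and from Basak \cite{Bas18}. Engel \cite{Eng26} recently used a period map to treat the unimodular Eisenstein lattice of signature $(12,1)$. The largest dimension in the literature is $13$, attained in \cite{All00a} (see the account in \cite{BM26}). Wang and Williams \cite{WW21} found many reflection groups by constructing free algebras of modular forms, mostly over the Eisenstein and Gaussian integers. Over the Eisenstein integers, free algebras occur only in bounded dimension by Maeda--Ohara \cite{MO25}.

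We show that over the Eisenstein integers the ball follows Kneser's pattern. A Hermitian lattice of signature $(n,1)$ is called \emph{Lorentzian}, and it is \emph{reflective} if the reflections in its unitary group generate a subgroup of finite index. Let $I_m$ be the Eisenstein lattice with an orthonormal basis of $m$ vectors.

\begin{theorem}[see \S\ref{sec:general}]\label{mth1}
\leavevmode
\begin{enumerate}
\item Let $L_0$ be any Lorentzian Hermitian lattice over the Eisenstein integers, with inner products in $\QQ(\sqrt{-3})$. For all sufficiently large $m$, the unitary group of $L_0\oplus I_m$ has a congruence subgroup that is generated by reflections.
\item For every $D$ there is an $n(D)$ such that every integral Lorentzian Eisenstein lattice $M$ with $\abs{\det M}\le D$ and $\rk M>n(D)$ is reflective.
\end{enumerate}
\end{theorem}

The main step is an explicit result on the lattices $\Lambda_{n,N}=\latt{-N}\oplus I_n$. Our conventions on integrality and discriminant kernels are given in \S\ref{sec:conventions}.

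\begin{theorem}[see \S\ref{sec:cyclic}]\label{mth2}
Let $N\ge2$ and $n\ge\max(N,3)$. The discriminant kernel of $\Lambda_{n,N}$ is generated by reflections in vectors of norm $1$ and $2$.
\end{theorem}

This disproves the conjecture above. For example, $\Lambda_{n,3}$ is a sublattice of the unimodular lattice $I_{n,1}$, and its discriminant kernel preserves $I_{n,1}$, so $I_{n,1}$ is reflective for all $n\ge3$. The values $N=2,3,5,10,11$ give five pairwise incommensurable reflection groups in $\PU(11,1)$. In general we obtain the following.

\begin{corollary}\label{cor:classes}
There is a constant $c_0>0$ such that for every odd $n\ge3$, at least $c_0\,n/\sqrt{\log n}$ commensurability classes of arithmetic lattices in $\PU(n,1)$ contain a group generated by reflections.
\end{corollary}

We sketch the proof of Theorem \ref{mth2}. The lattice $\Lambda_{n,N}$ is the complement of a vector $\kappa$ of norm $N$ in a unimodular lattice $L$. We define a graph whose vertices are vectors of norm one in $L$ that cut out a copy of $\Lambda_{n-1,N}$ or $\Lambda_{n-1,N-1}$. The theorem follows by induction if this graph is connected. By strong approximation, two vertices in general position can be joined in two steps after $L$ has been altered at the prime $3$. We then show that two such vertices stay connected when a lattice is replaced by one of its neighbors in the sense of Kneser \cite{Kne57}. We take two ideas from Allcock \cite{All00,All00a}: Heisenberg translations are products of reflections, and isotropic vectors can be reduced using a covering radius. The latter is needed only for $n=3$. No computer calculations are used.

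In \S\ref{sec:lattices} we collect facts on Hermitian lattices. The graph is defined in \S\ref{sec:frames}, and its behavior under passage to a neighbor is the subject of \S\ref{sec:neighbors}. We prove Theorem \ref{mth2} and Corollary \ref{cor:classes} in \S\ref{sec:cyclic}, and Theorem \ref{mth1} in \S\ref{sec:general}. The last section lists some problems that remain open.

\section{Hermitian lattices over the Eisenstein integers}\label{sec:lattices}

\subsection{Conventions}\label{sec:conventions}
Let $\omega=e^{2\pi i/3}$, $\cE=\ZZ[\omega]$ and $\theta=\omega-\bar\omega=\sqrt{-3}$, so that $\cE/\theta\cE=\F_3$. The trace $\cE\to\ZZ$ is surjective with kernel $\theta\ZZ$. Except for $L_0$ in Theorem \ref{mth1}, all lattices are \emph{integral}: they are free $\cE$-modules with a nondegenerate $\cE$-valued Hermitian form, linear in the first variable. The \emph{norm} of $x$ is $x^2=\latt{x,x}$. For a lattice $M$ we put
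$$M^*=\{x\in M\otimes\QQ:\ \latt{x,M}\subseteq\cE\}.$$
We call $M$ \emph{unimodular} if $M^*=M$, and we write $\ell(M)$ for the least number of generators of the $\cE$-module $M^*/M$. The \emph{discriminant kernel} $\Ut(M)$ is the subgroup of $\U(M)$ acting trivially on $M^*/M$. (The dual used in \cite{WW21} is $\theta^{-1}M^*$.) If $C\subseteq M$ is a primitive nondegenerate sublattice, then the projection $M^*\to C^*$ is onto. Hence
\begin{equation}\label{eq:sub}
\ell(C)\le\ell(M)+\rk M-\rk C,\qquad \Ut(C)=\{g\in\Ut(M):\ g=1\text{ on }C^\perp\}.
\end{equation}
Vectors of $M$ form a \emph{primitive system} if they are linearly independent modulo every prime of $\cE$. In a unimodular lattice one can find a vector having any prescribed inner products in $\cE$ with the members of a primitive system.

Let $U$ be the lattice with basis $z,z'$, where $z^2=z'^2=0$ and $\latt{z,z'}=1$. It has a primitive vector of every integral norm. By a \emph{cusp} of $M$ we mean a primitive isotropic vector. A cusp $z$ is \emph{split} if $\latt{z,M}=\cE$; it is then part of such a basis of an orthogonal summand $U$. Two cusps are \emph{adjacent} if their inner product is a unit. A unimodular Lorentzian plane has determinant $-1$, so it is isotropic and isometric to $U$.

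\subsection{Local-global principles}
For a prime $p$ put $M_p=M\otimes\ZZ_p$. We use the following local facts \cite{Jac62}. The lattice $M_p$ has a unimodular orthogonal summand of rank at least $\rk M-\ell(M)$. It has an orthogonal basis if it is unimodular or if $p\ne3$. A unimodular local lattice is determined by its rank and determinant, and by its rank alone if $p\neq3$. It splits off $U_p$ if its rank is at least $3$. Finally, Witt's theorem holds: an isometry between primitive submodules of a unimodular local lattice extends to the whole lattice (see \cite{Fir15}).

\begin{lemma}\label{lem:SA}
Let $C$ be a lattice with $\rk C>\ell(C)$, and let $(g_p)$ be a finite adelic point of its unitary group. If $C$ is indefinite, there is a $\gamma\in\U(C\otimes\QQ)$ with $g_p\in\Ut(C_p)\gamma$ for all $p$. If $\rk C\ge3$, there is a $\gamma$ with this property for all $p\neq3$.
\end{lemma}

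\begin{proof}
Since $\cE$ is a principal ideal domain, $(\det g_p)$ is the product of a global element of norm one and of local units of norm one. The former is the determinant of a rational isometry. The latter are determinants of elements of $\Ut(C_p)$, because $C_p$ has a vector whose norm is a unit. So we may assume $\det g_p=1$. The special unitary group is noncompact at $\infty$ in the first case and at $3$ in the second, and strong approximation \cite[Theorem 7.12]{PR94} gives the result.
\end{proof}

\begin{lemma}\label{lem:global}
\leavevmode
\begin{enumerate}
\item A Lorentzian lattice $M$ with $\rk M\ge\ell(M)+3$ splits off $U$.
\item Let $L$ be a unimodular Lorentzian lattice of rank at least $3$ and let $\kappa\in L$ be primitive of positive norm. Then $(L,\kappa)$ is determined up to isometry by $\rk L$ and $\kappa^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a nonzero rational isotropic vector $x$. By the local facts there are local isometries $g_p$, almost all trivial, such that $g_px$ is a split cusp of $M_p$. With $\gamma$ as in Lemma \ref{lem:SA}, the vector $\gamma x$ is a split cusp of $M$.

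(2) Two such lattices $L,L'$ have determinant $-1$. We may therefore place them in one rational space with the same $\kappa$. By the local facts, $g_pL'_p=L_p$ for some $g_p$ fixing $\kappa$. Apply Lemma \ref{lem:SA} to $C=L\cap\kappa^\perp$ and use \eqref{eq:sub}.
\end{proof}

\subsection{Reflections and translations}
For $r^2>0$ and a unit $\alpha\ne1$, let $\sigma_{r,\alpha}$ be the reflection that multiplies $r$ by $\alpha$ and fixes $r^\perp$. Let $W(M)$ be generated by the $\sigma_{r,\alpha}$ with $r\in M$, $r^2=1$, and the $\sigma_{r,-1}$ with $r\in M$, $r^2=2$. It is contained in $\Ut(M)$ and is normal in $\U(M)$.

Suppose $M=U\oplus K$. For $\lambda\in K$ and $\tau\in\cE$ with $\tau+\bar\tau=-\lambda^2$, the \emph{translation} $T_{\lambda,\tau}\in\Ut(M)$ at $z$ is
$$z\mapsto z,\qquad z'\mapsto z'+\lambda+\tau z,\qquad x\mapsto x-\latt{x,\lambda}z\quad(x\perp U).$$
We have
\begin{equation}\label{eq:T}
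T_{\lambda,\tau}T_{\lambda',\tau'}=T_{\lambda+\lambda',\,\tau+\tau'-\latt{\lambda',\lambda}},\qquad \tau\equiv\lambda^2\pmod\theta.
\end{equation}
The cusps $y$ with $\latt{y,z}=1$ are exactly the vectors $T_{\lambda,\tau}z'$. Together with $z$ they span $M$.

\begin{lemma}\label{lem:W}
Let $M=U\oplus K$ with $\rk K>\ell(K)$.
\begin{enumerate}
\item $W(M)$ contains all translations at $z$, and the isometries that act on $U$ by a unit scalar and fix $K$. The cusps $z$ and $z'$ are equivalent under $W(M)$.
\item Let $v_1,v_2\in K^*$ satisfy $v_1^2=v_2^2$, $v_1-v_2\in K$ and $\latt{v_1,K}=\latt{v_2,K}=\cE$. Then $v_1$ and $v_2$ are equivalent under $W(M)$.
\end{enumerate}
\end{lemma}

Part (1) follows the method of \cite{All00}, and part (2) is the Hermitian form of Eichler's criterion (cf.\ \cite{GHS09}).

\begin{proof}
(1) The element $g=\sigma_{z+z',-1}\,\sigma_{z-\omega z',1+\omega}$ of $W(M)$ fixes $K$, and
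$$gz=-\omega z,\qquad gz'=-\omega(z'-\theta z).$$
Hence $gT_{\lambda,\tau}g^{-1}=T_{-\bar\omega\lambda,\tau}$. The commutator of $g$ and $T_{\lambda,\tau}$ lies in $W(M)$ and has the form $T_{\omega\lambda,\tau'}$. So $W(M)$ contains a translation over every vector of $K$. The inner products in $K$ generate $\cE$, so by \eqref{eq:T} the commutators of these translations generate a group containing $T_{0,\theta}$. This gives all translations, and then $g$ gives the scalars. Finally $\sigma_{z+z',-1}z=-z'$.

(2) Translations at $z'$ take $v_i$ to $v_i+z'$. For $\lambda=v_2-v_1$ and $\tau=\latt{v_1,\lambda}$, the translation $T_{\lambda,\tau}$ takes $v_1+z'$ to $v_2+z'$.
\end{proof}

\section{Frames and their graph}\label{sec:frames}

\subsection{Pairs and frames}
Let $k\ge0$, $N\ge2$ and $k+N\ge3$. A \emph{pair} with parameters $(k,N)$ consists of a unimodular Lorentzian lattice $L$ of rank $k+N+2$ and a primitive vector $\kappa\in L$ of norm $N$. The pair is \emph{small} if $k+N=3$, and \emph{large} otherwise. We always write $\Lambda=L\cap\kappa^\perp$. By \eqref{eq:sub}, $\ell(\Lambda)\le1$ and $\Ut(\Lambda)$ is the stabilizer of $\kappa$ in $\U(L)$.

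A \emph{frame} is a set of $k+N$ orthonormal vectors of $L$, of which $N$ have sum $\kappa$. The \emph{type} of a vector $x$ is $\latt{x,\kappa}$, so a frame has $k$ members of type $0$ and $N$ members of type $1$. By Lemma \ref{lem:global} we may take $L=U\oplus I_{k+N}$, with $\kappa$ either a sum of $N$ basis vectors of $I_{k+N}$ or a vector of $U$. Thus frames exist, and
$$\Lambda\cong U\oplus I_k\oplus A_{N-1}\cong\Lambda_{k+N,N},\qquad A_{N-1}=\Big\{x\in I_N:\ \sum x_i=0\Big\}.$$
If the pair is large and $\Lambda=U\oplus K$ is any splitting, then
\begin{equation}\label{eq:hyp}
\text{the quadratic space $K/\theta K$ over $\F_3$ contains a hyperbolic plane.}
\end{equation}
Indeed, by Witt cancellation we may take $K=I_k\oplus A_{N-1}$. The nondegenerate part of $K/\theta K$ then has dimension at least $3$, except for $I_1\oplus A_2$, where it is $\latt{1}\oplus\latt{-1}$. Note that the sum of a hyperbolic quadratic form on $\F_3^2$ and an affine function takes every value at least twice.

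A cusp of $\Lambda$ is \emph{standard} if it is orthogonal to a frame. Standard cusps are split. If $z$ is orthogonal to the frame $F$ and $z'$ is a cusp of $\Lambda$ with $\latt{z,z'}=1$, then $\{x-\latt{x,z'}z:x\in F\}$ is a frame orthogonal to both $z$ and $z'$. In particular, cusps adjacent to standard cusps are standard.

\begin{lemma}\label{lem:small}
For a small pair, every split cusp of $\Lambda$ is standard, and any two of them are joined by a chain of adjacent cusps.
\end{lemma}

\begin{proof}
Here $K=I_k\oplus A_{N-1}$ is $I_1\oplus\latt2$ or $A_2$. We first show that every $\lambda\in K\otimes\QQ$ is within distance $1$ of $K$, and describe the case of equality. The covering radius of $\cE$ is $1/\sqrt3$. So the bound holds for $I_1\oplus\latt2$, and equality requires both coordinates of $\lambda$ to be centers of triangles of $\cE$.

We realize $A_2$ as $\{(a,b)\in I_2:a\equiv b\bmod\theta\}$. Let $p=(p_i)$ and $q=(q_i)$ be the barycentric coordinates of the two entries of $\lambda$ in unit triangles of $\cE$, with the corners indexed by their classes $i\in\F_3$. The two corners of class $i$ give a point of $A_2$ whose squared distance from $\lambda$ is
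$$1+\tfrac12(p\cdot p+q\cdot q)-p_i-q_i.$$
The average of these numbers with weights $(p_i+q_i)/2$ is $1-p\cdot q\le1$. If all are at least $1$, then $p\cdot q=0$, so without loss of generality $p_i=1$ and $q_i=0$ for some $i$. Then $q\cdot q=1$. Thus equality requires $\lambda\in I_2$.

Now let $z$ be standard, write $\Lambda=U\oplus K$ accordingly, and let $y$ be a split cusp with $h=\latt{y,z}\neq0$. By induction on $\abs h^2$, it suffices to find a cusp adjacent to $z$ whose inner product with $y$ has absolute value less than $\abs h$. Write $y/h=z'+\lambda+az$. The number
$$\latt{y/h,T_{\mu,\tau}z'}=\latt{\lambda,\mu}+a+\bar\tau$$
has real part $-(\lambda-\mu)^2/2$, and we can choose $\tau$ so that its imaginary part has absolute value at most $\sqrt3/2$. We are done unless $\lambda$ has distance $1$ from $K$ and this number is $\omega$ or $\bar\omega$ for every nearest point $\mu$. In that case $\latt{\lambda,\mu}+a\in\cE$ for all such $\mu$.

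For $I_1\oplus\latt2$ this is impossible, since two nearest points differ by a generator $f$ of $I_1$ and $\latt{\lambda,f}\notin\cE$. For $A_2$ we get $\latt{\lambda,K}\subseteq\cE$ and $a\in\cE$, so $\latt{y,\Lambda}\subseteq h\cE$. Since $y$ is split, $h$ is a unit. Then $\lambda\in K$, a contradiction.
\end{proof}

\subsection{The graph}

\begin{definition}
Let $(L,\kappa)$ be a large pair. A \emph{vertex} is a member of a frame, where we exclude the members of type $1$ if $N=2$. For a vertex $x$ put $\Lambda_x=\Lambda\cap x^\perp$. The graph $\cG(L,\kappa)$ has two kinds of edges. An \emph{orthogonal edge} joins two vertices in a common frame. A \emph{parallel edge} joins $x$ to $x+z$, where $z$ is any split cusp of $\Lambda_x$.
\end{definition}

The cusp of a parallel edge need not be standard. Part (2) of the next lemma shows that parallel edges are well defined and symmetric, and part (3) will allow us to move them.

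\begin{lemma}\label{lem:graph}
Let $(L,\kappa)$ be a large pair.
\begin{enumerate}
\item Consider one or two orthonormal vectors of types $0$ or $1$, at most $k$ of type $0$ and at most $N-1$ of type $1$. If they form a primitive system together with $\kappa$, then they lie in a frame.
\item Let $x$ be a vertex and $z$ a split cusp of $\Lambda_x$. Then some $T\in W(\Lambda)$ satisfies $Tz=z$ and $Tx=x+z$. The two ends of any edge form a primitive system together with $\kappa$.
\item Let $x,z$ be as in (2), and let $z_1\in\Lambda_x$ be a cusp with $\latt{z_1,z}=-1$. Then either $x+z$ and $x+z_1$ form an orthogonal edge, or there is an orthogonal edge each of whose ends is joined to both of them by orthogonal edges.
\item The vertices of all frames orthogonal to a given isotropic line lie in one connected component.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma \ref{lem:global}(2) to the complement of the given vectors and the projection of $\kappa$ to it.

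(2) Choose $U\subseteq\Lambda_x$ with first basis vector $z$, and write $\Lambda=U\oplus K$. Since $\kappa,x$ is a primitive system, there is a $\lambda\in K$ with $\latt{x,\lambda}=-1$. Take $T=T_{\lambda,\tau}$ and use Lemma \ref{lem:W}. The system $\kappa,x,z,z'$ is primitive, which gives the last claim for parallel edges. For orthogonal edges it is clear.

(3) The two vertices are orthogonal, have the same type, and form a primitive system with $\kappa$. By (1) they lie in a frame, unless they have type $0$ and $k=1$. In that case $N\ge3$. By Lemma \ref{lem:global}(2) their complement is $I_N\oplus\latt{-1}$, with $\kappa=e_1+\dots+e_N$ the sum of a basis of $I_N$. By (1), the edge $e_1,e_2$ has the required property.

(4) Let $z$ be a cusp on the line. Any two such frames differ by multiplying members of type $0$ by units and adding multiples of $z$ to the members, the multiples for type $1$ having sum zero. We can pass from one to the other by changing one member of type $0$, or two members of type $1$, at a time. As $k+N\ge4$, each step leaves a vertex unchanged.
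\end{proof}

A vertex $x$ determines the pair $(L\cap x^\perp,\kappa-\latt{\kappa,x}x)$, which has parameters $(k-1,N)$ or $(k,N-1)$. We may repeat this construction as long as the pair is large. The resulting set $\ff$ of removed vectors is called a \emph{partial frame}; we allow $\ff=\emptyset$. We speak of the vertices, frames and standard cusps \emph{of $\ff$}, meaning those of the resulting pair, and we call $\ff$ small or large accordingly. We write $\Lambda_\ff=\Lambda\cap\ff^\perp$ for its lattice, $\cG_\ff$ for its graph, and $\ff x$ for $\ff\cup\{x\}$. Vertices, edges and standard cusps of $\ff$ are also vertices, edges and standard cusps of $(L,\kappa)$.

\begin{theorem}\label{th:connected}
The graph of every large pair is connected.
\end{theorem}

The proof is by induction on the rank. It occupies \S\ref{sec:neighbors} and the first part of \S\ref{sec:cyclic}.

\section{Passing to a neighbor}\label{sec:neighbors}

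In this section $(L,\kappa)$ and $(L',\kappa)$ are large pairs in the same rational space, with $[L:L\cap L']=3$. We assume Theorem \ref{th:connected} for all pairs of smaller rank. Let $c:L\to\F_3$ be an $\cE$-linear map with kernel $L\cap L'$. Then $\theta L'\subseteq L$, and
\begin{equation}\label{eq:c}
c=\pm\latt{\,\cdot\,,w}\bmod\theta\qquad\text{for every }w\in\theta L'\setminus\theta L.
\end{equation}
Unless stated otherwise, frames, vertices and cusps belong to $(L,\kappa)$. A vertex $x$ is \emph{good} if $c(x)=0$ and $c$ is nonzero on $\Lambda_x$.

\begin{proposition}\label{prop:transport}
Good vertices are vertices of $(L',\kappa)$. If two good vertices are connected in $\cG(L,\kappa)$, then they are connected in $\cG(L',\kappa)$.
\end{proposition}

We may assume that $c$ is nonzero on $\Lambda$. We write $[x]$ for the component of $x$ in $\cG(L',\kappa)$.

\subsection{Standard cusps}

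\begin{lemma}\label{lem:psi}
There is a map $\psi$ from the standard cusps of $(L,\kappa)$ to the components of $\cG(L',\kappa)$ with the following properties.
\begin{enumerate}
\item Adjacent cusps have the same image.
\item If $z$ is orthogonal to a frame containing the good vertex $x$, then $x$ is a vertex of $(L',\kappa)$ and $\psi(z)=[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $c(z)\ne0$, and let $F$ be a frame orthogonal to $z$. Since $c(\kappa)=0$, we can add multiples of $z$ to the members of $F$ so as to obtain a frame in $\ker c$. This is a frame of $(L',\kappa)$, and we let $\psi(z)$ be the component of its vertices. By Lemma \ref{lem:graph}(4) it depends only on the line of $z$. Any one member of $F\cap\ker c$ can be left unchanged in this construction. So, for $c(z)\neq0$,
\begin{equation}\label{eq:psi}
\psi(z)=[x]\quad\text{for every vertex $x\in\ker c$ of a frame orthogonal to $z$.}
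\end{equation}

\emph{Step 1: adjacent cusps outside $\ker c$.} Let $\latt{z,z'}=1$ with $c(z),c(z')\ne0$, and let $F$ be a frame orthogonal to both. If $c$ vanishes at a vertex of $F$, then $\psi(z)=\psi(z')$ by \eqref{eq:psi}. Otherwise we may assume that $F$ has two vertices $x_1,x_2$ of the same type with $c(x_1)=c(x_2)\ne0$. For $N\ge3$ this is the pigeonhole principle, and for $N=2$ we have $k\ge2$ and may change a sign. Choose a unit $\varepsilon$ with $c(\varepsilon z)=c(x_1)$, and put
$$\lambda=\varepsilon(x_1-x_2),\qquad y=z'+\lambda-z.$$
The cusp $y$ is adjacent to $z$ and to $z'$. The frame $\{x-\latt{x,\lambda}z:x\in F\}$ is orthogonal to $z$ and $y$, and it contains
$$u=x_1-\bar\varepsilon z\in\ker c\qquad\text{and}\qquad x_2+\bar\varepsilon z\notin\ker c.$$
The frame $\{x+\latt{x,\lambda}z':x\in F\}$ is orthogonal to $z'$ and $y$, and it contains $x_1+\bar\varepsilon z'$ and $u'=x_2-\bar\varepsilon z'$.

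If $c(z')=-c(z)$, then $c(y)\ne0$ and $c(x_1+\bar\varepsilon z')=0$. So \eqref{eq:psi} gives $\psi(z)=\psi(y)=\psi(z')$.

If $c(z')=c(z)$, then $c(y)=c(u')=0$. We have $\psi(z)=[u]$, $\psi(z')=[u']$ and $u-u'=\bar\varepsilon y$. If $\kappa,u,y$ is a primitive system in $L'$, then $u,u'$ is a parallel edge of $\cG(L',\kappa)$ and we are done. Suppose that this fails both for $\varepsilon$ and for $\omega\varepsilon$. The system is primitive in $L$, so there is a vector
$$w=\alpha\kappa+\beta u+\gamma y\in\theta L'\setminus\theta L,\qquad\alpha,\beta,\gamma\in\{0,\pm1\},$$
and a similar vector $\tilde w$ for $\omega\varepsilon$. By \eqref{eq:c} we may assume $w\equiv\tilde w\bmod\theta L$. Replacing $\varepsilon$ by $\omega\varepsilon$ does not change $u$ and $y$ modulo $\theta L$, so $\tilde w$ has the same coefficients as $w$. Therefore
$$\tilde w-w=(\omega-1)(\beta\bar\omega\bar\varepsilon z+\gamma\lambda)\in\theta L'.$$
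Since $c(\lambda)=0$ and $c(z)\ne0$, we get $\beta=0$. But then $u$ and $x_2+\bar\varepsilon z$ have the same inner product with $w$, contrary to \eqref{eq:c}.

\emph{Step 2: cusps in $\ker c$.} Let $z$ be standard with $c(z)=0$, and write $\Lambda=U\oplus K$ with $K=I_k\oplus A_{N-1}$. For $y=T_{\lambda,\tau}z'$ we have $c(y)=c(z')+c(\lambda)$. Let $Z\subsetneq K$ be the set of $\lambda$ where this vanishes. We claim that the cusps $y$ with $\lambda\notin Z$ are connected to each other by chains of adjacent cusps of the same kind. By Step 1 we can then define $\psi(z)=\psi(y)$.

Let $R$ be the set of vectors of norm $1$ or $2$ in $K$; it generates $K$. For $\mu\in R$ there is a unit $\eta$ of trace $-\mu^2$, and $y$ is adjacent to $T_{\lambda,\tau}T_{\mu,\eta}z'$. We first connect $y$ to $y+\theta z$. If $k\ge1$, choose $\mu$ of norm $1$ with $\lambda+\mu\notin Z$, and use $T_{\mu,\omega}=T_{0,\theta}T_{\mu,\bar\omega}$. If $k=0$, then $N\ge4$, so some $\mu$ of norm $2$ has $c(\mu)=0$, and we use
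$$T_{\mu,-1}T_{\omega\mu,-1}T_{\bar\omega\mu,-1}=T_{0,-\theta}.$$

It remains to see that $K\setminus Z$ is connected by steps in $R$. We may assume $Z\ne\emptyset$, so that $c$ is nonzero on $R$. For $\lambda\in Z$, the points $\lambda+\mu$ with $\mu\in R$ and $c(\mu)\ne0$ are connected outside $Z$. Indeed, if $c(\mu)=c(\mu')$ we pass through $\lambda+\mu+\mu'$, and the step from $\lambda+\mu$ to $\lambda-\bar\omega\mu$ changes the sign of $c(\mu)$. Moreover, a step inside $Z$ can be translated out of $Z$ by such a $\mu$. So every path in $K$ with ends outside $Z$ can be pushed off $Z$. This proves the claim.

\emph{Step 3.} Property (1) is now known unless $c(z)=c(z')=0$. In that case choose $\mu\in R$ with $c(\mu)\ne0$. The cusp $T_{\mu,\eta}z'$ lies outside $\ker c$ and is adjacent to both $z$ and $z'$, so $\psi(z)=\psi(z')$. For (2), either $z$ or a cusp of $\Lambda_x$ adjacent to $z$ lies outside $\ker c$, because $x$ is good. That cusp is orthogonal to a frame containing $x$, and we apply (1) and \eqref{eq:psi}.
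\end{proof}

\subsection{Proof of Proposition \ref{prop:transport}}
Call a partial frame $\ff$ \emph{active} if $c$ is nonzero on $\Lambda_\ff$. Call it \emph{settled} if $\psi$ is constant on its standard cusps, and denote the value by $\psi(\ff)$. Small partial frames are settled by Lemmas \ref{lem:small} and \ref{lem:psi}. We prove the following by descending induction on $\abs\ff$.
\begin{itemize}
\item[$(*)$] If $\ff$ is large and active, then $\ff x$ is settled for every vertex $x$ of $\ff$, and $\psi(\ff x)$ takes the same value at the two ends of every edge of $\cG_\ff$.
\end{itemize}
For $\ff=\emptyset$ this gives the proposition, by Lemma \ref{lem:psi}(2). For $\ff\ne\emptyset$ it implies that $\ff$ is settled, because $\cG_\ff$ is connected. So in proving $(*)$ we know that $\ff x$ is settled whenever it is active. For brevity we call $x$ active or settled if $\ff x$ is, and we call $\psi(\ff x)$ the value of $x$.

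Two settled ends of an orthogonal edge have a common standard cusp, and hence the same value. If the partial frames $\ff x$ are small, the same holds for parallel edges by Lemma \ref{lem:small}, and $(*)$ follows. So assume that they are large. For any edge $x,x'$, the last claim of Lemma \ref{lem:graph}(2) gives $\Lambda_{\ff x}+\Lambda_{\ff x'}=\Lambda_\ff$. Thus \emph{every edge has an active end}.

\emph{Step 1: two settled ends of a parallel edge have the same value.} Let the edge be $x,x+z$, with $x$ active. Write $H=\Lambda_{\ff x}=U\oplus K$, where $U$ has basis $z,z'$. Consider the cusps
$$z_1=-T_{\lambda,\tau}z',\qquad c(z_1)=-c(z')-c(\lambda)-\lambda^2c(z).$$
Suppose that $c$ is nonzero on $H\cap z_1^\perp$, as it is when $c(z_1)\neq0$. Then $x+z_1$ is active. By Lemma \ref{lem:graph}(3), and since every edge has an active end, $x+z_1$ has the same value as $x+z$. We may then replace $z$ by $z_1$.

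Since $c$ is nonzero on $H$, at most one replacement achieves $c(z)\ne0$. Then $c(z_1)$ takes every value, by \eqref{eq:hyp}. If $c(x)\ne0$, we replace $z$ by a $z_1$ with $c(z_1)=-c(x)$ and interchange the two ends of the edge. So we may assume $c(x)=0$ and $c(z)\ne0$.

By \eqref{eq:hyp} there are two vectors $\lambda$ with $c(z_1)=0$ that are distinct modulo the radical of $K/\theta K$. If $c$ vanishes on $H\cap z_1^\perp$, then $c=-c(z)\latt{\,\cdot\,,z_1}$ on $H$, and this determines $\lambda$ modulo the radical. We can therefore choose $z_1$ such that $c(z_1)=0$ and $c$ is nonzero on $H\cap z_1^\perp$. Now $x$ and $x+z_1$ are good. For a suitable $\mu\in H\cap z_1^\perp$ the vector $z+\mu$ lies in $L'$; it is orthogonal to $\kappa$ and $x$, and has inner product $-1$ with $z_1$. Hence $x,x+z_1$ is a parallel edge of $\cG(L',\kappa)$. By Lemma \ref{lem:psi}(2) its ends have the same value.

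\emph{Step 2: every vertex is settled.} Let $x$ be a vertex of $\ff$ that is not active. Every vertex $x'$ of $\ff x$ is joined to $x$ in $\cG_\ff$, so $\ff x'$ is active and therefore settled. The graph $\cG_{\ff x}$ is a connected subgraph of $\cG_\ff$. By the above, $\psi(\ff x')$ is independent of $x'$. Every standard cusp of $\ff x$ is a standard cusp of some $\ff x'$, so $x$ is settled. This proves $(*)$. \qed

\section{The lattices \texorpdfstring{$\Lambda_{n,N}$}{Lambda(n,N)}}\label{sec:cyclic}

\subsection{Connectedness}
Let $(L,\kappa)$ be a large pair. Put $s=1$ if $N\ge3$ and $s=0$ if $N=2$. Every frame contains a vertex of type $s$, so it suffices to connect any two vertices of this type. We first move them into general position.

\begin{lemma}\label{lem:generic}
Let $x_1$ be a vertex of type $s$. Every component of $\cG(L,\kappa)$ contains a vertex $x_2$ of type $s$ such that $\latt{x_2,x_1}\equiv-s\bmod\theta$ and $\kappa,x_1,x_2$ is a primitive system. Its Gram determinant is prime to $3$.
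\end{lemma}

\begin{proof}
For $g=\latt{x_2,x_1}$ the Gram determinant is
\begin{equation}\label{eq:det}
\Delta(N)=(N-s)(1-\abs g^2)-s\abs{1-g}^2.
\end{equation}
It is prime to $3$ if $g\equiv-s\bmod\theta$, and then the system is independent modulo $\theta$.

Choose a frame $F$ whose vertices lie in the given component, and a cusp $z$ orthogonal to it. Since $\latt{\Lambda,x_1}=\cE$, either $z$ or an adjacent cusp has inner product with $x_1$ prime to $\theta$. By Lemma \ref{lem:graph}(4) we may assume that it is $z$. Write $\Lambda=U\oplus K$ with $U$ orthogonal to $F$, and let $x\in F$ have type $s$. The vertex
$$x_2=T_{\lambda,\tau}(x+z')=x+z'+\lambda+(\tau-\latt{x,\lambda})z$$
is joined to $T_{\lambda,\tau}x$, so it lies in the given component by Lemma \ref{lem:graph}(4). Modulo $\theta$, the number $g$ is a polynomial in $\lambda$ with quadratic part $\latt{z,x_1}\lambda^2$. By \eqref{eq:hyp} we have $g\equiv-s$ for all $\lambda$ in some coset $\lambda_0+\theta K$.

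Let $Y$ be the primitive hull of $\kappa,x_1,z$. It suffices to choose $\lambda$ in this coset so that $x+z'+\lambda$ is nonzero in $L/(Y+\pi L)$ for every prime $\pi\nmid3$. The image of $K$ in $L/Y$ has rank at least $\rk K-1\ge2$. Choose a basis $(b_i)$ of $L/Y$ such that the image of $\theta K$ is spanned by the $d_ib_i$, with $d_1\mid d_2\mid\cdots$ and $d_2\ne0$. First adjust $\lambda$ so that the second coordinate of $x+z'+\lambda$ is nonzero. Then adjust the first coordinate so that it is prime to every $\pi\nmid d_1$ that divides the second. This deals with all $\pi\nmid d_1$.

If $\pi\mid d_1$ and $\pi\nmid3$, then $K\subseteq Y+\pi L$. The submodule $K+\cE(x+z')$ is primitive of rank at least $4$, so it is not contained in $Y+\pi L$. Hence $x+z'+\lambda\notin Y+\pi L$ for every $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:connected}]
Assume the theorem in smaller rank. We must connect two vertices $x_1,x_2$ as in Lemma \ref{lem:generic}. If $g=\latt{x_2,x_1}$ is zero, they form an edge by Lemma \ref{lem:graph}(1). So let $g\ne0$. Let $P$ be the span of $\kappa,x_1,x_2$, and let $\widehat P=P+\cE x$ be the abstract lattice of rank four defined by
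$$x^2=1,\qquad\latt{x,\kappa}=s,\qquad\latt{x,x_1}=\latt{x,x_2}=0.$$
By \eqref{eq:det}, both $\det P=\Delta(N)$ and $\det\widehat P=\Delta(N-s)$ are negative. So the component of $x$ orthogonal to $P$ has positive norm $\delta=\det\widehat P/\det P$. The lattice $C=L\cap P^\perp$ is positive definite of rank at least $3$. It represents $\delta$ rationally, so we may regard $x$ as a vector of $L\otimes\QQ$. Also $\ell(C)\le2$, by \eqref{eq:sub} applied to $C\subseteq L\cap x_1^\perp$.

For every $p$, the inclusion of $P_p$ extends to a primitive embedding of $\widehat P_p$ in $L_p$. For $p=3$ we have $L_3=P_3\oplus C_3$, and the unimodular lattice $C_3$ has a primitive vector of norm $\delta\in\ZZ_3$. For $p\ne3$, the lattice $\widehat P_p$ has an orthogonal basis containing $x$ and $x_1$. It therefore embeds primitively in $(I_2\oplus U\oplus U)_p$, and hence in $L_p$, whose rank is at least $6$. By Witt's theorem we can make the embedding the identity on $P_p$.

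These embeddings send $x$ to $g_px$, with $g_p\in\U(C\otimes\QQ_p)$, and we can take $g_p=1$ for almost all $p$. Choose $\gamma$ by the second case of Lemma \ref{lem:SA}. Define a unimodular lattice $L^\sharp$ by
$$L^\sharp_3=\gamma g_3^{-1}L_3,\qquad L^\sharp_p=L_p\quad(p\ne3).$$
Then $\kappa,x_1,x_2,\gamma x$ is a primitive system in $L^\sharp$. By Lemma \ref{lem:graph}(1), both $x_1$ and $x_2$ are joined to $\gamma x$ in $\cG(L^\sharp,\kappa)$.

We return to $L$ through a chain of neighbors. Let $A\ne L$ be a unimodular lattice that contains $P$ and agrees with $L$ away from $3$. Choose $b\in L\setminus A$ with $\theta b\in A$, and put
$$A'=\{a\in A:\latt{a,b}\in\cE\}+\cE b.$$
This is a unimodular lattice with $[A:A\cap A']=3$, and $A'\cap L$ strictly contains $A\cap L$. Starting from $L^\sharp$ we reach $L$ in finitely many steps. At each step $P$ is primitive in both lattices, and $P_3$ is an orthogonal summand of $A_3$. The map $c$ of \S\ref{sec:neighbors} vanishes on $P$, so it is nonzero on $A\cap P^\perp$. Thus $x_1$ and $x_2$ are good vertices at every step. By Proposition \ref{prop:transport} they are connected in $\cG(L,\kappa)$.
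\end{proof}

\subsection{Generation by reflections}

\begin{proof}[Proof of Theorem \ref{mth2}]
Write $\Lambda_{n,N}=\Lambda$ for a pair with parameters $(n-N,N)$. We claim that $W(\Lambda)$ is transitive on standard cusps. For small pairs this follows from Lemmas \ref{lem:small} and \ref{lem:W}(1). For a large pair, by induction the standard cusps of the partial frame $\{x\}$ lie in one orbit, for every vertex $x$. The two ends of an orthogonal edge give the same orbit, since they have a common standard cusp. So do the two ends of a parallel edge, by Lemma \ref{lem:graph}(2). The claim follows from Theorem \ref{th:connected}.

The group $\Ut(\Lambda)$ permutes the standard cusps. Modulo $W(\Lambda)$, any of its elements therefore fixes a standard cusp $z$, and after a translation it also fixes $z'$. It is then an isometry of $I_k\oplus I_N$ fixing the sum of the basis vectors of $I_N$. These isometries form the group $(\cE^\times\wr S_k)\times S_N$, which lies in $W(\Lambda)$.
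\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
Let $N$ run through the squarefree integers with $2\le N\le n$ whose prime factors are all congruent to $2$ modulo $3$. Their number is asymptotic to a positive multiple of $n/\sqrt{\log n}$ (see \cite{Wir61}). Since $n+1$ is even, the unitary group of $\Lambda_{n,N}$ is quasi-split at a prime $p\equiv2\bmod3$ if and only if $p\nmid N$. The adjoint groups are therefore pairwise non-isomorphic over $\QQ$, and the corresponding arithmetic lattices are pairwise incommensurable.
\end{proof}

\section{Arbitrary lattices}\label{sec:general}

For $N\ge2$, $d\ge1$ and $r,m\ge0$ put
$$M(N,d,r,m)=\latt{-N}\oplus\latt{d^2}^{\oplus r}\oplus I_m.$$

\begin{theorem}\label{th:diagonal}
Fix $N,d,r$. For all sufficiently large $m$, the lattice $M=M(N,d,r,m)$ satisfies $\Ut(M)=W(M)$.
\end{theorem}

The case $r=0$ is Theorem \ref{mth2}. We will lower $r$ by passing to the complement of a vector whose norm does not depend on $m$.

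\subsection{Reduction to a hyperplane}
Let $b$ be the basis vector of $\latt{-N}$. For a positive multiple $t$ of $d$, let $v$ be the sum of $b/N$ and of $t^2$ basis vectors of $I_m$, none of them among the first $N+1$. Then $v\in M^*$, and its norm is $\rho=t^2-1/N$.

\begin{proposition}\label{prop:hyperplane}
There is a $t$, depending only on $N,d,r$, such that $\Ut(M)=W(M)\cdot\Ut(M\cap v^\perp)$ for all sufficiently large $m$.
\end{proposition}

\begin{proof}
We view $M$ as a sublattice of $\Lambda=\Lambda_{r+m,N}$ with $\Lambda/M\cong(\cE/d\cE)^r$, and $\Lambda$ as the lattice of a pair $(L,\kappa)$. Then $v\in\Lambda^*$ and $\Ut(M)\subseteq\Ut(\Lambda)$. The group $\Ut(M)$ acts on
$$\cV=\{v'\in v+M:\ v'^2=\rho,\ \latt{v',M}=\cE\}.$$
By \eqref{eq:sub}, we must show that it preserves the $W(M)$-orbit of $v$.

A \emph{splitting} is a couple $S=(z,z')$ of standard cusps with $\latt{z,z'}=1$. Let $\|\cdot\|_S$ be the Euclidean length for which $z$, $z'$ and a frame orthogonal to them form an orthonormal basis. Then $\abs{\latt{a,a'}}\le\|a\|_S\|a'\|_S$. Put $B=\abs{\Lambda^*/M}=N^2d^{2r}$. For a constant $C\ge1$, say that a splitting $(y,y')$ is \emph{close} to $S$ if $\|y\|_S,\|y'\|_S\le C$, and put
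$$\cV(S)=\{v'\in\cV:\ \abs{\latt{v',z}},\ \abs{\latt{v',z'}}\le BC\}.$$

For any pair, the discriminant kernel is finitely generated and transitive on splittings. We can therefore choose $C$ so that, in each of the finitely many pairs whose parameters have sum at most $2r+5$, any two splittings are joined by a chain of close ones. We also take $C$ so large that $v\in\cV(S_0)$ for a fixed splitting $S_0$ of $\latt{-N}\oplus I_{N+1}$. Neither $B$ nor $C$ depends on $t$ or $m$. Now fix $t$ so that
$$\rho\ge B^2+4\qquad\text{and}\qquad B\sqrt{\rho+4B^2C^2}<\rho.$$

\emph{Step 1: for large $m$, the set $\cV(S)$ is nonempty and lies in one $W(M)$-orbit $\varphi(S)$, and close splittings give the same orbit.} Fix a frame orthogonal to $S$. The group $\Lambda^*/M$ is generated by the projections to $\kappa^\perp$ of the unit multiples of the basis vectors of $L$. So there is a $u\in v+M$ with $\|u\|_S\le B$. Let $v_1,v_2\in\cV(S)$, if there are such vectors, and let $(y,y')$ be close to $S$. We have $\|v_i\|_S^2\le\rho+4B^2C^2$. The coordinates of $u,v_1,v_2,y,y'$ along the members of type $0$ lie in $\cE$, so the number of nonzero ones is bounded independently of $m$ and $S$. For large $m$ we can thus find as many members $f,f',\dots$ of type $0$ as we need that are orthogonal to all these vectors and lie in a single class of $\Lambda/M$.

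The vectors $f-f'$ and $f+\omega f'+\bar\omega f''$ lie in $M$ and have norms $2$ and $3$. The number $\rho-u^2$ is an integer, and is at least $4$. So it is the norm of a sum $a$ of such vectors with disjoint supports, including one of the form $f-f'$. Put $v_3=u+a$. For an unused member $\tilde f$ of the same class, $\latt{v_3,f-\tilde f}=1$. Hence $v_3\in\cV(S)\cap\cV(y,y')$.

For $i=1,2$ we have $\abs{\latt{v_i,v_3}}=\abs{\latt{v_i,u}}<\rho$, so $v_i$ and $v_3$ span a positive definite plane. By \eqref{eq:sub} and Lemma \ref{lem:global}(1), its complement in $M$ contains a copy of $U$. By Lemma \ref{lem:W}(2), $v_i$ is equivalent to $v_3$ under $W(M)$. This proves Step 1. Note that $\varphi(gS)=g\varphi(S)$ for $g\in\Ut(M)$, and so $\varphi(gS)=\varphi(S)$ for $g\in W(M)$.

\emph{Step 2: $\varphi$ is constant.} We show by descending induction that $\varphi$ is constant on the splittings of every partial frame $\ff$. If the parameters of $\ff$ have sum at most $2r+5$, this follows from the choice of $C$. Otherwise each vertex $x$ of $\ff$ has a value $\varphi(\ff x)$, and the ends of an orthogonal edge have the same value. By Theorem \ref{th:connected} it suffices to treat a parallel edge $x,x+z$. Write $H=\Lambda_{\ff x}=U\oplus K$, where $U$ has basis $z,z'$. By Lemma \ref{lem:graph}(3) we may replace $z$ by any cusp $z_1\in H$ with $\latt{z_1,z}=-1$.

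We have $\rk K\ge2r+4$ and $\ell(K\cap M)\le\ell(K)+2r\le2r+1$. So $K\cap M$ splits off $U_p$ at every prime $p$, and there are $\mu,\mu'\in K\cap M$ with
$$\mu^2\equiv\mu'^2\equiv0,\qquad\latt{\mu,\mu'}\equiv1\pmod d.$$
For $z_1=-T_{\mu,\tau}z'$, the inner products with $\mu'$ and $dz$ show that $\latt{z_1,H\cap M}=\cE$. It follows that $\latt{x+z_1,\Lambda_\ff\cap M}=\cE$. We make this replacement, interchange the two ends of the edge, and make such a replacement once more. With $H,K,\mu,\mu'$ now referring to the new edge, we have
$$\latt{x,\Lambda_\ff\cap M}=\cE,\qquad\latt{z,H\cap M}=\cE.$$

Choose $y\in H\cap M$ with $\latt{y,z}=-1$. By adding a combination of $\mu$ and $\mu'$, make $y$ orthogonal to both modulo $d$. Then add $\mu+\beta\mu'$, where $\beta+\bar\beta=-y^2$. Now $y^2\equiv0$ and $\latt{y,\mu'}\equiv1$ modulo $d$. Adding a multiple of $dz$ gives an isotropic vector $z_1\in H\cap M$ with $\latt{z_1,z}=-1$. Its inner products with $\mu'$ and $dz$ show that it is a split cusp of $H\cap M$.

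Complete $z_1$ to a copy $U_1$ of $U$ in $H\cap M$. Since $x\perp U_1$, there is a $\lambda\in\Lambda_\ff\cap M\cap U_1^\perp$ with $\latt{x,\lambda}=-1$. A translation by $\lambda$ at $z_1$ fixes $\ff$ and sends $x$ to $x+z_1$. It lies in $W(M)$ by Lemma \ref{lem:W}(1). So $x$ and $x+z_1$ have the same value, which proves Step 2.

The constant value of $\varphi$ is $\varphi(S_0)=W(M)v$, and it is preserved by $\Ut(M)$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th:diagonal}]
We use induction on $r$, for all $N$ simultaneously. Let $r\ge1$, choose $t$ by Proposition \ref{prop:hyperplane}, and put $N_1=N\rho=Nt^2-1$ and $D=N_1d^2$. Since $D$ does not depend on $m$, it suffices to show that
\begin{equation}\label{eq:merge}
M\cap v^\perp\cong M(D,d,r-1,m).
\end{equation}
Let $M_1=\latt{-N}\oplus I_m$ and $H=M_1\cap v^\perp$. Choose a basis vector $f$ of $I_m$ with $\latt{f,v}=1$. Then $M_1=H+\cE f$ and $M_1^*=M_1+\cE v$. So $H^*/H$ is generated by the projection $f_1=f-v/\rho$, which has norm $1-N/N_1$. As $Nv$ is primitive in $M_1$, we get $H^*/H\cong\cE/N_1\cE$.

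Let $b_1$ be the basis vector of one summand $\latt{d^2}$, and put $H_1=H\oplus\cE b_1$. Since $N_1$ is prime to $t$, the vector $y=(t/d)f_1+b_1/d^2$ generates $H_1^*/H_1\cong\cE/D\cE$, and
$$y^2\equiv-\frac{Nt^2}{N_1d^2}+\frac1{d^2}=-\frac1D\pmod\ZZ.$$
Take a new vector $\kappa_1$ of norm $D$ and adjoin $y+\kappa_1/D$ to $H_1\oplus\cE\kappa_1$. The result is a unimodular lattice in which $\kappa_1$ is primitive with complement $H_1$. By Lemma \ref{lem:global}(2), $H_1\cong\Lambda_{m,D}$. This proves \eqref{eq:merge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mth1}]
(1) Hermitian spaces over $\QQ(\sqrt{-3})$ are classified by their signature and their determinant modulo norms. So $L_0\otimes\QQ$ contains a lattice $\Lambda_0\cong\Lambda_{r,N}$ of full rank, for some $r\ge0$ and $N\ge1$. Choose $d\ge2$ with $d\Lambda_0\subseteq L_0\subseteq d^{-1}\Lambda_0^*$. Then $M=d\Lambda_0\oplus I_m\cong M(Nd^2,d,r,m)$ satisfies
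$$M\subseteq L_0\oplus I_m\subseteq M^*.$$
Hence $\Ut(M)$ is a congruence subgroup of $\U(L_0\oplus I_m)$. By Theorem \ref{th:diagonal} it is generated by reflections for all large $m$.

(2) The number $\ell(M)$ is bounded in terms of $D$. Since $U$ contains a vector of norm one, repeated use of Lemma \ref{lem:global}(1) gives $M\cong L_0\oplus I_m$, with $L_0$ Lorentzian of rank at most $\ell(M)+2$. There are only finitely many integral lattices $L_0$ of bounded rank and determinant, and we apply (1) to each of them.
\end{proof}

\section{Open questions}
The method leaves the following problems unresolved.
\begin{enumerate}
\item All of our groups have cusps, and the proof uses them throughout. Are there cocompact reflection groups in $\PU(n,1)$ for arbitrarily large $n$?
\item For which imaginary quadratic fields does Theorem \ref{mth1} hold? We used that $1+\omega$ is a unit (Lemma \ref{lem:W}), that $\cE$ has a small covering radius (Lemma \ref{lem:small}), and that it has the residue field $\F_3$ (Lemma \ref{lem:psi}).
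\item We have not made $n(D)$ explicit. How fast does it grow? In particular, can the condition $n\ge N$ in Theorem \ref{mth2} be replaced by one that is sublinear in $N$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ABSW08} I.~Agol, M.~Belolipetsky, P.~Storm and K.~Whyte, \emph{Finiteness of arithmetic hyperbolic reflection groups}, Groups Geom. Dyn. \textbf{2} (2008), 481--498.

\bibitem{All00} D.~Allcock, \emph{New complex- and quaternion-hyperbolic reflection groups}, Duke Math. J. \textbf{103} (2000), 303--333.

\bibitem{All00a} D.~Allcock, \emph{The Leech lattice and complex hyperbolic reflections}, Invent. Math. \textbf{140} (2000), 283--301.

\bibitem{Bas18} T.~Basak, \emph{A new complex reflection group in $PU(9,1)$ and the Barnes--Wall lattice}, arXiv:1804.05778.

\bibitem{BM26} T.~Basak and J.~McCammond, \emph{Lorentzian lattices from graphs}, arXiv:2611.35602.

\bibitem{Bel16} M.~Belolipetsky, \emph{Arithmetic hyperbolic reflection groups}, Bull. Amer. Math. Soc. \textbf{53} (2016), 437--475.

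\bibitem{DM86} P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem{Eng26} P.~Engel, \emph{A modular interpretation of $\PU(I_{12,1}^{\cE})\backslash\mathbb B^{12}$}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem{Fir15} U.~A.~First, \emph{Witt's extension theorem for quadratic spaces over semiperfect rings}, J. Pure Appl. Algebra \textbf{219} (2015); arXiv:1408.0522.

\bibitem{GHS09} V.~Gritsenko, K.~Hulek and G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra \textbf{322} (2009), 463--478.

\bibitem{Jac62} R.~Jacobowitz, \emph{Hermitian forms over local fields}, Amer. J. Math. \textbf{84} (1962), 441--465.

\bibitem{Kap19} M.~Kapovich, \emph{Lectures on complex hyperbolic Kleinian groups}, arXiv:1911.12806.

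\bibitem{Kne57} M.~Kneser, \emph{Klassenzahlen definiter quadratischer Formen}, Arch. Math. \textbf{8} (1957), 241--250.

\bibitem{Kne81} M.~Kneser, \emph{Erzeugung ganzzahliger orthogonaler Gruppen durch Spiegelungen}, Math. Ann. \textbf{255} (1981), 453--462.

\bibitem{MO25} Y.~Maeda and K.~Ohara, \emph{Finiteness of free algebras of modular forms on unitary groups}, arXiv:2505.13698.

\bibitem{MPP21} A.~Mark, J.~Paupert and D.~Polletta, \emph{Picard modular groups generated by complex reflections}, arXiv:2112.07797.

\bibitem{Nik07} V.~V.~Nikulin, \emph{Finiteness of the number of arithmetic groups generated by reflections in Lobachevsky spaces}, Izv. Math. \textbf{71} (2007), 53--56.

\bibitem{PR94} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Pro86} M.~N.~Prokhorov, \emph{Absence of discrete groups of reflections with a noncompact fundamental polyhedron of finite volume in a Lobachevskii space of high dimension}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{50} (1986), 413--424.

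\bibitem{Vin84} E.~B.~Vinberg, \emph{Absence of crystallographic groups of reflections in Lobachevskii spaces of large dimension}, Trudy Moskov. Mat. Obshch. \textbf{47} (1984), 68--102.

\bibitem{WW21} H.~Wang and B.~Williams, \emph{Free algebras of modular forms on ball quotients}, arXiv:2105.14892.

\bibitem{Wir61} E.~Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber multiplikative Funktionen}, Math. Ann. \textbf{143} (1961), 75--102.

\end{thebibliography}

\end{document}
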